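\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{expls}[thm]{Examples}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ranexp}{\RR_{\mathrm{an},\exp}}
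\newcommand{\set}[1]{\left\{#1\right\}}
\numberwithin{equation}{section}

\title[Integer-valued log-exp-analytic germs]{Integer-valued log-exp-analytic germs of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilkie conjectured that every integer-valued function of at most exponential growth definable in $\Ranexp$ is eventually an exponential polynomial. We disprove this conjecture and determine how far it is true: given a positive definable germ $h$, it holds for the functions bounded by $4^xe^{h(x)}$ if and only if $\int^\infty h(x)x^{-2}\,dx$ converges. If the integral diverges, every definable germ lies within $4^xe^{h(x)}$ of an integer-valued one. We also find the optimal growth constant in the corresponding problem for concordant functions.
\end{abstract}

\maketitle

\section*{Introduction}

This paper settles a conjecture of Wilkie on the Hardy field $\HH$ of germs at $+\infty$ of functions definable in the o-minimal structure $\Ranexp$ \cite{DM,DMM}. We call $f\in\HH$ \textbf{integer-valued} if $f(n)\in\ZZ$ for all sufficiently large $n\in\NN$, and we call $f$ an \textbf{exponential polynomial} if it is a finite sum $\sum_jP_j(x)\alpha_j^x$ with $P_j\in\RR[X]$ and $\alpha_j>0$.

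By a theorem of P\'olya \cite{Polya}, an integer-valued entire function bounded by a multiple of $C^{|z|}$, with $C<2$, is a polynomial. Jones, Thomas and Wilkie \cite{JTW} gave a first analogue for definable functions, and Wilkie \cite{Wilkie} proved the analogue for $\HH$ with the same constant $2$. His paper ends with the following conjecture; see also \cite[Conjecture 3.5]{BMRW}.

\begin{conj}[Wilkie]
Let $f\in\HH$ be integer-valued, and assume that $|f|<e^{rx}$ for some $r>0$. Then $f$ is an exponential polynomial.
\end{conj}

\begin{rmk}
The formulation in \cite{BMRW} also asks that the $\alpha_j$ be algebraic integers and that the $P_j$ have rational coefficients. The Fibonacci numbers of even index show that algebraic coefficients have to be allowed. We have stated the weakest form, because this is the one we refute.
\end{rmk}

The best result known to us is due to Bhardwaj, McCulloch, Ramachandran and Woo \cite{BMRW}, who prove the conjecture for $r\le(1+10^{-5})\log2$. Jones and Qiu \cite{JQ} treat weaker integrality assumptions under stronger growth bounds. Our results (Theorems \ref{rigidity} and \ref{interpolation} below) give a complete answer:

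\begin{mainthm}
Let $h\in\HH$ be positive.
\begin{enumerate}
\item If $\int^\infty h(x)x^{-2}\,dx$ converges, then every integer-valued $f\in\HH$ with $|f|\le4^xe^h$ is an exponential polynomial.
\item If $\int^\infty h(x)x^{-2}\,dx$ diverges, then there are continuum many integer-valued $f\in\HH$ with $|f|\le4^xe^h$ that are not exponential polynomials.
\end{enumerate}
In particular, Wilkie's conjecture holds for $r\le\log4$ and fails for every $r>\log4$.
\end{mainthm}

Thus the conjecture holds under the bound $4^x\exp(x/(\log x)^2)$, and it fails under the bound $4^x\exp(x/\log x)$.

The number $4$ is the one suggested by the classical theory of integer-valued holomorphic functions, see Pisot \cite{Pisot}, Buck \cite{Buck} and Yoshino \cite{Yoshino}. That theory yields exponential polynomials when a certain set has transfinite diameter less than $1$. For the growth bound $C^x$, the relevant set is the segment $[0,C]$, of transfinite diameter $C/4$. However, analytic continuation to a half-plane cannot explain part (1) once $C$ reaches $4$, as the integer-valued function $\Gamma(2x+1)/\Gamma(x+1)^2$ shows. Nor does it produce definable functions for part (2).

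Our approach to both parts comes from the construction of Ilyashenko algebras by Galal, Kaiser and Speissegger \cite{GKS}. They write each germ in $\HH$ as a convergent series in finitely many monomials $e^{-\psi}$, and they use Kaiser and Speissegger \cite{KS} to continue these monomials to complex domains on which their asymptotic relations persist. They then deal with one monomial at a time, from the slowest to the fastest, each time in the coordinate $\psi$ that turns the monomial into $e^{-x}$. We need quantitative versions of these steps. The width of the domains gives part (1), and an iteration through the coordinates $x/(\log x)^7$, $x/(\log\log x)^7,\dots$ gives part (2).

Section \ref{results} contains the precise statements, and Section \ref{outline} describes the proofs and the other ideas they borrow.

\section{Main definitions and results}\label{results}

For germs $f,g$ at $+\infty$, we write $f\prec g$ if $f=o(g)$, $f\preceq g$ if $f=O(g)$, $f\asymp g$ if $f\preceq g\preceq f$, and $f\sim g$ if $f/g\to1$. A germ is \textbf{small} if it tends to $0$. ``Definable'' means definable with parameters in $\Ranexp$. We use freely that germs in $\HH$ are eventually monotone, so that a germ in $\HH$ with arbitrarily large zeros is zero. The $k$-th iterates of $\log$ and $\exp$ are denoted by $\log_k$ and $\exp_k$, and for $k\ge1$ we set
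$$\eps_k:=\frac1{\log_1\cdots\log_k}=\frac{x\log_k'}{\log_k}.$$

\begin{df}
A positive germ $h\in\HH$ is \textbf{subcritical} if $\int^\infty h(x)x^{-2}\,dx$ converges, and \textbf{supercritical} otherwise.
\end{df}

Each $x\eps_k$ is supercritical, because $\eps_k/x=\log_{k+1}'$.

\begin{thm}[Rigidity]\label{rigidity}
Let $f\in\HH$ be integer-valued, and assume that $f\preceq4^xe^h$ for some subcritical $h$. Then
$$f=\sum_jP_j(x)\alpha_j^x,$$
where the $P_j$ are nonzero polynomials with real algebraic coefficients and the $\alpha_j$ form a finite set, closed under conjugation over $\QQ$, of numbers $4\cos^2(\pi t)$ with $t\in\QQ\cap[0,\frac12)$.
\end{thm}

\begin{thm}[Interpolation]\label{interpolation}
Let $h$ be supercritical, let $g\in\HH$, and let $(\xi_n)$ be any sequence of real numbers. Then there is $f\in\HH$ such that $|f-g|\le4^xe^h$ and $f(n)\in\xi_n+\ZZ$ for all sufficiently large $n$.
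\end{thm}

Together, these theorems determine all rates of growth of integer-valued germs.

\begin{cor}\label{classes}
Let $g\in\HH$ be positive. There is an integer-valued $f\in\HH$ with $f\asymp g$ if and only if one of the following holds:
\begin{enumerate}
\item $g\asymp x^d\left(4\cos^2(\pi/q)\right)^x$ for integers $d\ge0$ and $q\ge1$ with $q\ne2$;
\item $g=4^xe^h$ for some supercritical $h$.
\end{enumerate}
In the second case, we can choose $f\sim g$.
\end{cor}

\begin{expls}
\begin{enumerate}
\item There are integer-valued germs in $\HH$ asymptotic to $e^{2x}$, to $(9/2)^x$ and to $5^x\log x$.
\item An integer-valued $f\in\HH$ with $f\prec\big(\frac{3+\sqrt5}2\big)^x$ has the form $P_1(x)+P_2(x)2^x$. So the constant $2^{1+10^{-5}}$ in \cite[Theorem 1.2]{BMRW} can be replaced by any number below $\frac{3+\sqrt5}2$. The Fibonacci numbers of even index show that this is optimal.
\item Every subset of $\NN$ agrees, up to a finite set, with $\set{n:\ f(n)\in\ZZ}$ for some definable $f$ satisfying $|f|\le4^x\exp(x/\log x)$.
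\end{enumerate}
\end{expls}

Our method also applies to Pila's notion of concordance, as studied in \cite{BMRW}. For $l\ge1$, a germ $f\in\HH$ is \textbf{$l$-concordant} if there is $a$ such that, for all integers $j_0,\dots,j_l>a$, some polynomial in $\ZZ[X]$ agrees with $f$ at $j_0,\dots,j_l$. Set $\gamma_l:=1+\frac12+\dots+\frac1l$. By \cite[Theorem 1.3]{BMRW}, an $l$-concordant germ bounded by $C^x$ is a polynomial if $C<e^{\gamma_l}+1$. The optimal constant is $4e^{\gamma_l}$:

\begin{thm}[Concordance]\label{concordance}
Let $l\ge1$ and $C>0$.
\begin{enumerate}
\item If $C<4e^{\gamma_l}$, then every $l$-concordant $f\in\HH$ with $f\preceq C^x$ is a polynomial.
\item If $C>4e^{\gamma_l}$, then there is an $l$-concordant $f\in\HH$ with $f\sim C^x$.
\end{enumerate}
\end{thm}

\section{Outline of proof}\label{outline}

Throughout the proofs, $a$ denotes a large element of $\frac12+\NN$, and
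$$J_n:=\set{j\in\NN:\ a<j\le n}.$$
Given positive numbers $s_j$ for $j\in J_n$, their \textbf{Blaschke product} is
$$B(\zeta):=\prod_{j\in J_n}\frac{\zeta-s_j}{\zeta+s_j}.$$
It has modulus $1$ on the imaginary axis. From $|\zeta+s|^2=|\zeta-s|^2+4s\re\zeta$ and $\log(1+t)\le t$, we obtain, for either sign of $\re\zeta$,
\begin{equation}\label{blaschke}
\log\frac1{|B(\zeta)|}\le2\re\zeta\sum_{j\in J_n}\frac{s_j}{|\zeta-s_j|^2}.
\end{equation}

All three theorems depend on one question: \textit{how large can a convergent series in given monomials be at $n$, if its coefficients are of moderate size and it vanishes at the other points of $J_n$?} For bounded holomorphic functions on the right half-plane, the Blaschke product with $s_j=j$ gives the answer $4^{-n}$, up to a power of $n$.

\subsection*{Rigidity}
A small monomial that decays more slowly than every $e^{-cx}$ stays small on a domain $|\arg z|\le\frac\pi2+\eps_k(|z|)$, which is wider than a half-plane. This improves $4^{-n}$ to $4^{-n}\exp(-cn\eps_k(n))$. The difficulty is that a germ also involves faster monomials, which may be small only on domains narrower than a half-plane. An approximation with error $e^{-Rx}$, as used in \cite{Wilkie,BMRW}, is too coarse to preserve a subexponential gain. We therefore split the germ into pieces, each with its own domain, and integrate one kernel against each piece along a different contour (Section \ref{schwarz_section}).

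Siegel's lemma then shows that $f$ satisfies a linear recurrence with polynomial coefficients. This use of it follows Perelli and Zannier \cite{PZ}; auxiliary functions were applied to P\'olya's theorem by Waldschmidt \cite{Wal}, and to definable functions in \cite{JQ}. Finally, a monodromy argument determines the solutions in $\HH$ of such recurrences (Section \ref{rigidity_section}).

\subsection*{Interpolation}
Set $\phi_i:=x/(\log_i)^7$. The Blaschke product in the coordinate $\phi_k$ shows that the size $4^{-n}\exp(-O(n\eps_k(n)))$ is attained by superpositions of the \textit{real} powers $e^{-\lambda\phi_k}$, $\lambda\ge0$. A power series only provides integer powers. We show that, on $J_n$ and with coefficients of acceptable size, the real powers of $e^{-\phi_1}$ are polynomials in $1/\phi_1$ and $e^{-\phi_1}$, and the fractional powers of $e^{-\phi_{i+1}}$ are superpositions of real powers of $e^{-\phi_i}$; in both cases, a common weight factor is needed (Section \ref{construction_section}). This yields polynomials in finitely many fixed germs that change the value at $n$ without changing the earlier values. Adding up multiples of them, in the manner of St\"ackel \cite{St}, gives a convergent series and hence a definable function (Section \ref{interpolation_section}).

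\section{Monomials on sectors}

We begin with the two results from \cite{KS} on which \cite{GKS} is based.

\begin{fact}[{\cite[Section 2]{KS}}]\label{series}
There is a multiplicative group $\LL$ of positive germs in $\HH$, containing $x$ and exactly one germ from each $\asymp$-class of nonzero germs, such that the following hold.
\begin{enumerate}
\item Every nonzero $f\in\HH$ has the form $m_0\,G(m_1,\dots,m_t)$, where $m_0,\dots,m_t\in\LL$, the germs $m_1,\dots,m_t$ are small, and $G$ is a convergent real power series with $G(0)\ne0$. The resulting series $\sum_{m\in\LL}c_mm$ depends only on $f$, and each of its subseries is the series of a germ in $\HH$. The $m$ with $c_m\ne0$ are called the \textbf{principal monomials} of $f$.
\item $\LL=\set{e^\psi:\ \psi\in\UU}$, where $\UU$ is the set of germs all of whose principal monomials tend to $+\infty$.
\item $\HH$ is the increasing union of the sets $\EE\circ\log_k$, where $\EE$ is an $\RR$-algebra containing $\exp_i$ and $1/\exp_i$ for all $i\ge0$. Every nonzero $v\in\EE$ satisfies $v\asymp x^d$ for some $d\in\ZZ$, or $v\succ x^d$ for all $d$, or $v\prec x^d$ for all $d$.
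\end{enumerate}
\end{fact}

We let $\HH_0$ be the set of germs of exponential height at most $0$, in the sense of \cite{KS}, and we set $\LL_0:=\LL\cap\HH_0$. Only the following properties of $\HH_0$ are needed.

\begin{fact}[{\cite[Section 2, Application 1.3 and Corollary 1.6]{KS}}]\label{height}
\leavevmode
\begin{enumerate}
\item $\HH_0$ is a differential subfield of $\HH$ containing $\RR$, $x$ and every $\log_k$. The group $\LL_0$ is convex in $\LL$, and a germ belongs to $\HH_0$ if and only if its principal monomials belong to $\LL_0$.
\item If $g\in\HH_0$, then $g(x^c)$ and $g(x+c)$ belong to $\HH_0$ for all $c>0$.
\item Every $g\in\HH_0$ has a holomorphic continuation to some right half-plane. If $g\to+\infty$, then $|g(z)|\to\infty$ as $|z|\to\infty$ in this half-plane.
\end{enumerate}
\end{fact}

In the terminology of \cite{KS}, the convexity in (1) holds because the exponential height of a monomial is its level, and (2) is Application 1.3 for the germs $x^{1/c}$ and $x-c$, which have height and level $0$.

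\begin{lemma}\label{membership}
\begin{enumerate}
\item If $\psi\in\UU$ and $\psi\preceq x^2$, then $\psi\in\HH_0$.
\item If $g\in\HH_0$ and $g\preceq\log x$, then $e^g\in\HH_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The principal monomials of $\psi$ lie between $1$ and $x^2$.

(2) Split the series of $g$ as $g=\psi+c+g_1$, with $\psi\in\UU$, $c\in\RR$ and $g_1\in\HH_0$ small. Then $e^\psi\in\LL$ lies between two powers of $x$, so $e^\psi\in\LL_0$. The principal monomials of $e^{g_1}=\sum g_1^\nu/\nu!$ are products of those of $g_1$, so they also belong to $\LL_0$.
\end{proof}

\begin{lemma}\label{dichotomy}
If $h$ is subcritical, then $h\prec x\eps_k$ for all $k$. If $h$ is supercritical, then $h\succ x\eps_k$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
The first claim holds because $x\eps_k$ is supercritical and $h/(x\eps_k)$ has a limit in $[0,+\infty]$. For the second, choose $k\ge1$ with $h\circ\exp_k\in\EE$. Substituting $\exp_k$ turns the integral of $h/x^2$ into that of
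$$v:=(h\circ\exp_k)\cdot\frac{\exp_1\cdots\exp_k}{(\exp_k)^2}\in\EE.$$
As this integral diverges, Fact \ref{series}(3) gives $v\succeq1/x$. This means that $h\succeq x\eps_k\succ x\eps_{k+1}$.
\end{proof}

\subsection*{Convention}
We denote a germ and its holomorphic continuation by the same letter, and we write $z=re^{\ii\theta}$. We let $S(a)$ be the region $r>a$, $|\theta|<2\pi$ of the Riemann surface of the logarithm.

\begin{lemma}\label{sectors}
Every $g\in\HH_0$ has a holomorphic continuation to some $S(a)$, without zeros if $g\ne0$. The following hold uniformly in $\theta$ as $r\to\infty$.
\begin{enumerate}
\item If $g(x)\to c\in\RR$, then $g(z)\to c$.
\item If $g\ne0$ and $\log|g|\prec\log x$, then $g(z)/g(r)\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The germ $g(x^6)$ has a continuation to a right half-plane, and we compose it with $z^{1/6}$. If $g\ne0$, the same applies to $1/g$, so there are no zeros for large $a$. For (1), we may assume $g\ne c$ and apply Fact \ref{height}(3) to $1/|g(x^6)-c|$. Next, for $g\ne0$ and $\tau:=xg'/g\in\HH_0$, we have
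\begin{equation}\label{rotation}
\log\frac{g(re^{\ii\theta})}{g(r)}=\ii\int_0^\theta\tau(re^{\ii t})\,dt.
\end{equation}
In the situation of (2), the limit of $\tau$ must be $0$, so (2) follows from (1).
\end{proof}

The next lemma describes domains on which a small monomial $e^{-\psi}$ remains small.

\begin{lemma}\label{domains}
Let $\psi\in\HH_0$ tend to $+\infty$, and set $y:=\psi/x$ and $\tau:=xy'/y$.
\begin{enumerate}
\item Assume that $\psi\prec x$. Then, for all sufficiently large $k$, we have $\re\psi(z)\to+\infty$ as $r\to\infty$ with $|\theta|\le\frac\pi2+\eps_k(r)$.
\item Assume that $x\preceq\psi\preceq x\log x$, and set $\omega:=|\tau|+(\log x)^{-2}$. Then $\tau$ is small, $\tau/y\prec\eps_k$ for all $k$, and
$$\re\psi(z)\ge\tfrac12\,y(r)\re z$$
for all sufficiently large $z$ with $|\theta|<\frac\pi2$ and $\re z\ge8r\omega(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\psi$ increases and $y$ decreases, $\tau$ is negative and has a limit $c\in[-1,0]$. By \eqref{rotation} and Lemma \ref{sectors}(1), we have $|\psi(z)|\sim\psi(r)$ and $\arg\psi(z)=(1+c)\theta+o(1)$. This proves the claim if $c<0$.

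Assume $c=0$, so that $\psi\succ\sqrt x$. Since $\log y\to-\infty$, the germ $x|\tau|$ is supercritical, and so $\tau\succ\eps_k$ for large $k$. In particular, Lemma \ref{sectors}(2) applies to $\tau$. For large $r$ and $|\theta|\le\frac\pi2+\eps_k(r)$, we now get from \eqref{rotation} that
$$|\arg\psi(z)|\le\left(\frac\pi2+\eps_k(r)\right)\left(1-\frac{|\tau(r)|}2\right)\le\frac\pi2-\frac{|\tau(r)|}2.$$
Hence $\re\psi(z)\ge\psi(r)|\tau(r)|/4\to+\infty$.

(2) The germ $\tau$ is small because $\log y\prec\log x$. Since $1/y$ has a finite limit, $x|\tau|/y=x^2|(1/y)'|$ is zero or subcritical, so $\tau/y\prec\eps_k$. Lemma \ref{sectors}(1) for $\tau/\omega$ and Lemma \ref{sectors}(2) for $\omega$ give $|\tau(z)|\le2\omega(r)$ for large $r$. By \eqref{rotation}, it follows that $|y(z)-y(r)|\le4\omega(r)y(r)$ for large $r$ and $|\theta|<\frac\pi2$. Therefore $\re\psi(z)\ge y(r)(\re z-4r\omega(r))$, which gives the claim.
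\end{proof}

\section{A Schwarz lemma for several domains}\label{schwarz_section}

\begin{df}
A \textbf{layering} consists of an integer $k\ge1$, a number $a\in\frac12+\NN$ with $\log_ka\ge2$, and $C^1$ functions
$$\omega_p:[a,\infty)\to(0,\tfrac12]\quad\text{and}\quad u_p:[a,\infty)\to(0,\infty),\qquad p=1,\dots,d,$$
such that $\omega_p$ is nonincreasing, $u_p$ is nondecreasing and $\omega_p/u_p\prec\eps_k$. (We allow $d=0$.) Its \textbf{domains} are the following subsets of $\CC$:
\begin{align*}
\Omega_0&:=\set{z:\ r\ge a,\ |\theta|\le\tfrac\pi2+\eps_k(r)},\\
\Omega_p&:=\set{z:\ r\ge a,\ \re z\ge r\omega_p(r)}\qquad(1\le p\le d).
\end{align*}
A sequence $(v(j))_{j>a}$ is \textbf{layered} if $v=v_0+\dots+v_d+v_\infty$, where $v_p$ is holomorphic in a neighbourhood of $\Omega_p$ for $0\le p\le d$, and
\begin{enumerate}
\item[(i)] $|v_0|\le1$ on $\Omega_0$;
\item[(ii)] $|v_p(z)|\le\exp(-2u_p(r)\re z)$ on $\Omega_p$, for $1\le p\le d$;
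\item[(iii)] $|v_\infty(j)|\le j^{-j}$ for all integers $j>a$.
\end{enumerate}
\end{df}

If the absolute values of the coefficients of a linear combination of layered sequences have sum at most $1$, then this combination is again layered.

\begin{prop}\label{schwarz}
For every layering there is $c>0$ such that, for all sufficiently large $n$, every layered $v$ vanishing on $J_{n-1}$ satisfies
$$|v(n)|\le4^{-n}\exp(-cn\eps_k(n)).$$
\end{prop}

\begin{proof}
Choose $T\ge2$ such that $8/T^2\le u_p(a)$ for $p=1,\dots,d$. Set $R(\zeta):=\zeta/(1+\zeta/C)^2$, with $C>T$ so large that $|R(\zeta)-\zeta|\le\frac14$ for $|\zeta|\le T$. Choose $T'>T$ such that $|R(\zeta)|\le\frac14$ for $|\zeta|\ge T'$, and let $C'$ be the supremum of $|R|$ on the sector $|\arg\zeta|\le\frac{3\pi}4$. Let $B$ be the Blaschke product with $s_j=j$, and set
$$\sigma:=\frac{n\eps_k(n)}{2C'(T'+1)^2}\qquad\text{and}\qquad K(z):=\frac{\exp(\sigma R(z/n))}{B(z)}.$$
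The poles of $K$ in $\Omega_0$ are the points of $J_n$, and they are simple. We have
\begin{equation}\label{weight}
|\exp(\sigma R(z/n))|\le
\begin{cases}
\exp\left(\frac\sigma4+\frac\sigma n\re z\right)&\text{if }r\le Tn,\\
\exp\left(\frac\sigma4\right)&\text{if }r\ge T'n.
\end{cases}
\end{equation}
We claim that, uniformly in $v$ as $n\to\infty$,
\begin{equation}\label{pieces}
\Big|\sum_{j\in J_n}v_p(j)\res_jK\Big|\le e^{\sigma/4+o(\sigma)}\qquad\text{for }p=0,\dots,d,\infty.
\end{equation}
For finite $p$, we write the sum as an integral of $v_pK$ over the boundary of a truncation of $\Omega_p$. This boundary consists of an inner arc $r=a$, an outer arc and two sides. Its length is $O(n^2)=e^{o(\sigma)}$, since $\theta$ is monotone along each side, so it suffices to bound $|v_pK|$ on it. On the inner arc we have $|z-j|\ge j/(2a+1)$, so $\log(1/|B|)\le O(\log n)$ by \eqref{blaschke}, and the required bound follows from \eqref{weight}.

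\subsection*{Case $p=0$}
We truncate at $r=n^2$. On the outer arc, $1/B$ is bounded independently of $n$ by \eqref{blaschke}, and \eqref{weight} applies. On the sides we have $\re z<0$, so $|1/B|\le1$, and \eqref{weight} gives $|K|\le e^{\sigma/4}$ unless $Tn\le r\le T'n$. In this remaining range, for large $n$, we have
$$\re z=-r\sin\eps_k(r)\le-n\eps_k(n)\quad\text{and}\quad\sum_{j\in J_n}\frac j{|z-j|^2}\ge\frac1{3(T'+1)^2}.$$
By \eqref{blaschke} and the choice of $\sigma$, it follows that
$$\log|K(z)|\le C'\sigma-\frac{2n\eps_k(n)}{3(T'+1)^2}\le0.$$

\subsection*{Case $1\le p\le d$}
We truncate at $r=Tn$. For large $n$ we have $\sigma/n\le u_p(a)$, so that $\log|v_pK|\le\frac\sigma4+\Delta$, where
$$\Delta:=\Big(2\sum_{j\in J_n}\frac j{|z-j|^2}-u_p(r)\Big)\re z.$$
On the outer arc, $|z-j|\ge Tn/2$, so $\Delta\le0$ by the choice of $T$. On the sides, $\re z=r\omega_p(r)\le r/2$, so $|z-j|^2\ge(r^2+j^2)/2$ and $j/|z-j|^2\le2/\sqrt{rj}$. Summing over $j$ gives
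$$\Delta\le\omega_p(r)\left(8\sqrt{nr}-ru_p(r)\right)\le16n\,\frac{\omega_p(r)}{u_p(r)}.$$
If $r\le\sqrt n$, the first bound is at most $4n^{3/4}=o(\sigma)$. If $r\ge\sqrt n$, the second bound is $o(n\eps_k(\sqrt n))=o(\sigma)$.

\subsection*{Case $p=\infty$}
For $j\in J_n$, we have
\begin{equation}\label{residue}
\frac1{|B'(j)|}=2j\prod_{i\in J_n\setminus\{j\}}\frac{i+j}{|i-j|}\le\frac{(n+j)!}{j!\,(j-1)!\,(n-j)!}\le\frac{n(2n)^{2j}}{j!^2},
\end{equation}
where the first inequality comes from inserting the factors with $1\le i<a$. By \eqref{weight} and (iii), the left-hand side of \eqref{pieces} is therefore at most
$$ne^{\sigma/4}\sum_j\frac{(4en^2)^j}{j!^3}\le n\exp\left(\frac\sigma4+3(4en^2)^{1/3}\right).$$
This finishes the proof of \eqref{pieces}.

\medskip
For $j=n$, the factors inserted in \eqref{residue} tend to $1$, so $1/|B'(n)|\sim n\binom{2n}n$. Since $R(1)\ge\frac34$, we obtain $|\res_nK|\ge4^ne^{3\sigma/4}$ for large $n$. If $v$ vanishes on $J_{n-1}$, adding the estimates \eqref{pieces} gives $|v(n)|\le4^{-n}e^{-\sigma/2+o(\sigma)}$, as required.
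\end{proof}

The proposition applies to all translates of a germ at once:

\begin{lemma}\label{decomposition}
Let $f\in\HH$ be nonzero with $\log|f|\preceq x$, and let $\psi_0\in\UU$ be such that $f\asymp e^{\psi_0}$. Then there are a layering, with $a$ as large as we wish, and $C\ge1$ such that the sequence
$$C^{-\nu-1}j^{-\mu}e^{-\psi_0(j)}f(j+\nu),\qquad j>a,$$
is layered for all integers $\mu,\nu\ge0$.
\end{lemma}

\begin{proof}
By Fact \ref{series}, we have $f=e^{\psi_0}G(e^{-\psi_1},\dots,e^{-\psi_t})$, where $\psi_1,\dots,\psi_t\in\UU$ tend to $+\infty$. Call the variable $X_q$ of $G$ \textit{slow} if $\psi_q\prec x$, and \textit{fast} if $\psi_q\succ x\log x$. We number the remaining variables $X_1,\dots,X_d$ so that $\psi_1\le\dots\le\psi_d$. By Lemma \ref{membership}(1), $\psi_0$ belongs to $\HH_0$, and so does $\psi_q$ unless $X_q$ is fast.

Sorting the terms of $G$, we write
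$$G=G_0+X_1G_1+\dots+X_dG_d+G_\infty,$$
where $G_0$ involves only slow variables, $G_p$ involves only slow variables and $X_1,\dots,X_p$, and each term of $G_\infty$ contains a fast variable. These series converge and are bounded on a common polydisc about $0$. Correspondingly, $e^{-\psi_0}f=g_0+\dots+g_d+g_\infty$, and $g_\infty\prec x^{-x}$.

Choose $k$ such that Lemma \ref{domains}(1) applies to all slow variables. For $1\le p\le d$, set $y_p:=\psi_p/x$, $\tau_p:=xy_p'/y_p$ and
$$\omega_p:=8\left((\log x)^{-2}+|\tau_1|+\dots+|\tau_p|\right).$$
Let $u_p:=y_p/4$ if $y_p$ is unbounded, and let $u_p$ be the constant $\frac15\lim y_p$ otherwise. Since $1\preceq y_q\preceq u_p$ for $q\le p$, Lemma \ref{domains}(2) shows that $\omega_p$ is small and $\omega_p/u_p\prec\eps_k$. So these data form a layering for every sufficiently large $a$.

Let $\Omega_0'$ be defined like $\Omega_0$, with $a/2$ in place of $a$. For large $a$, the functions $g_0$ and $\psi_0'$ are holomorphic and bounded near $\Omega_0'$, by Lemmas \ref{domains}(1) and \ref{sectors}(1). On $\Omega_p\subseteq\Omega_0$, we have $\re z\ge8r/(\log r)^2$ and $\re\psi_q(z)\ge\frac12y_q(r)\re z$ for $1\le q\le p$. Hence, for large $a$, the arguments of $G_p$ stay in the polydisc, and $g_p$ is holomorphic near $\Omega_p$ with
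$$g_p(z)=O\left(\exp(-2u_p(r)\re z)\right).$$

For $p\ge1$, moving $z\in\Omega_p$ to the right increases $r$, $\re z$ and $\re z/r$. So $z+\nu\in\Omega_p$, and $g_p(z+\nu)$ satisfies the same bound as $g_p(z)$. Moving $z\in\Omega_0$ to the right keeps it in $\Omega_0'$: this is clear if $\re z\ge0$, and otherwise $|\im z|\ge a/2$ and both $r$ and $|\theta|$ decrease until the imaginary axis is reached. In particular, $\psi_0(z+\nu)-\psi_0(z)=O(\nu)$ on $\Omega_0$. For a suitable $C$, the functions
$$v_p(z):=C^{-\nu-1}z^{-\mu}e^{\psi_0(z+\nu)-\psi_0(z)}g_p(z+\nu),\qquad p=0,\dots,d,\infty,$$
therefore satisfy (i)--(iii).
\end{proof}

\section{Proof of the Rigidity Theorem}\label{rigidity_section}

A germ $f\in\HH$ is \textbf{P-recursive} if
\begin{equation}\label{recurrence}
\sum_{\nu=0}^dp_\nu(x)f(x+\nu)=0
\end{equation}
for some $p_0,\dots,p_d\in\RR[X]$, not all zero. We use Siegel's lemma in its usual form: $E$ homogeneous linear equations in $U>E$ unknowns, with integer coefficients bounded by $A\ge1$, have a nonzero integer solution bounded by $(UA)^{E/(U-E)}$.

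\begin{prop}\label{auxiliary}
Let $f\in\HH$ be integer-valued and bounded by $e^{O(x)}$, and assume that $f$ is not P-recursive. Then there are $k\ge1$, $c>0$ and $a$, with $a$ as large as we wish, such that the following holds for infinitely many $n$: some $\ZZ[x]$-linear combination $F$ of the germs $f(x+\nu)$, $\nu\in\NN$, vanishes on $J_{n-1}$ and satisfies
$$0<|F(n)|\le|f(n)|\,4^{-n}\exp(-cn\eps_k(n)).$$
\end{prop}

\begin{proof}
Since $f$ is nonzero and integer-valued, we have $|f|\ge1$, so $\log|f|\preceq x$. Take $\psi_0$, a layering and $C$ from Lemma \ref{decomposition}, such that $f(j)\in\ZZ$ for all integers $j>a$. For large $N$, set $D:=\lceil N^{2/3}\rceil$, and consider
$$F(x)=\sum_{0\le\mu,\nu<D}c_{\mu\nu}\,x^\mu f(x+\nu).$$
The vanishing of $F$ on $J_N$ amounts to at most $N$ equations in $D^2\ge N^{4/3}$ unknowns, with integer coefficients of size $e^{O(N)}$. So there is a nonzero integer solution with $H:=\max|c_{\mu\nu}|\le\exp(O(N^{2/3}))$.

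By assumption, the germ $F$ is nonzero. Let $n>N$ be the least integer greater than $a$ with $F(n)\ne0$. The sequence $F(j)j^{-D}e^{-\psi_0(j)}/(D^2HC^D)$ is layered, so Proposition \ref{schwarz} gives
$$|F(n)|\le D^2HC^Dn^D\,e^{\psi_0(n)}\,4^{-n}\exp(-cn\eps_k(n)).$$
Here $e^{\psi_0}\asymp f$ and $\log(D^2HC^Dn^D)=O(n^{2/3}\log n)=o(n\eps_k(n))$. The proposition follows with $c/2$ in place of $c$.
\end{proof}

\begin{prop}\label{precursive}
Every P-recursive $f\in\HH$ is a finite sum $\sum_jR_j(x)\alpha_j^x$ with $R_j\in\RR(X)$ and $\alpha_j>0$.
\end{prop}

\begin{proof}
Let $f\ne0$ satisfy \eqref{recurrence}; after a translation of the equation, we may assume $p_0p_d\ne0$. We have $f'/f\preceq\log x$. Otherwise $f(x+1)/f(x)$ or its reciprocal would dominate all powers of $x$, and the last or the first term of \eqref{recurrence} would dominate all others. Write $f=e^\psi G(m_1,\dots,m_t)$ as in Fact \ref{series}. Then $\psi\preceq x\log x$ and $\psi'\preceq\log x$, so by Lemma \ref{membership} and Fact \ref{height}(2), the germs $\psi$ and $q_\nu:=e^{\psi(x+\nu)-\psi(x)}$ belong to $\HH_0$.

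Call a germ \textit{negligible} if it is $\prec$ every nonzero germ in $\HH_0$. The negligible germs form an $\HH_0$-module that is closed under translation to the right and meets $\HH_0$ only in $0$. By Fact \ref{height}(1), each $m_i\notin\LL_0$ is negligible. Replacing these $m_i$ by $0$ in $G(m_1,\dots,m_t)$ yields a germ $g\in\HH_0$ with limit $G(0)\ne0$ such that $e^{-\psi}f-g$ is negligible. By \eqref{recurrence}, the germ $\sum_\nu p_\nu q_\nu g(x+\nu)\in\HH_0$ is then negligible, hence zero. So $f_0:=e^\psi g$ also satisfies \eqref{recurrence}.

By Lemma \ref{sectors}, $f_0$ has a continuation without zeros to some $S(a)$, and $f_0'/f_0=\psi'+g'/g=O(\log r)$ there. On the other hand, solving \eqref{recurrence} repeatedly for its first term extends $f_0$ from the half-plane $\re z>a$ to a meromorphic function $\Phi$ on $\CC$. Since $S(a)$ is connected, the lift of $\Phi$ to $S(a)$ equals the first continuation. Thus $\Phi$ has no zeros or poles in $|z|>a$, and so $\Phi=Re^E$ with $R$ rational and $E$ entire. As $E'=O(\log r)$, the function $E'$ is a constant $\lambda$. Absorbing a constant into $R$, we get $f_0=R(x)e^{\lambda x}$, where $\lambda=\lim f_0'/f_0$ and hence $R$ are real.

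The germ $f-f_0$ satisfies \eqref{recurrence}, and $f-f_0\prec x^{-N}e^{\lambda x}$ for all $N$. If it is nonzero, we repeat the argument and obtain a solution $R_1(x)e^{\lambda_1x}\sim f-f_0$, necessarily with $\lambda_1<\lambda$. The solutions obtained in this way are linearly independent. The space of solutions in $\HH$ has dimension at most $d$, because a solution vanishing at $d$ consecutive large integers vanishes at all later ones. So the process stops.
\end{proof}

\begin{fact}[Cantor \cite{Cantor}]\label{cantor}
Let $(a_n)$ be a sequence of algebraic integers and $Q\in\CC[X]$ be nonzero. If $\sum Q(n)a_nz^n$ is a rational function, then so is $\sum a_nz^n$.
\end{fact}

\begin{cor}\label{integral_recursive}
Let $f\in\HH$ be integer-valued and P-recursive. Then $f=\sum_jP_j(x)\alpha_j^x$, where the $P_j$ are nonzero polynomials with real algebraic coefficients and the $\alpha_j$ form a finite set of positive algebraic integers closed under conjugation.
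\end{cor}

\begin{proof}
Write $f=\sum R_j(x)\alpha_j^x$ with distinct $\alpha_j$ and nonzero $R_j$, and let $Q$ be a common denominator of the $R_j$. By Fact \ref{cantor}, the series $\sum_{n>a}f(n)z^n\in\ZZ[[z]]$ is rational. By Fatou's lemma, its reduced denominator can be taken in $1+z\ZZ[z]$. So $f(n)=\sum P_i(n)\beta_i^n$ for large $n$, where the $P_i$ are nonzero polynomials with algebraic coefficients and the $\beta_i$ form a set of nonzero algebraic integers closed under conjugation. Now multiply both expressions for $f(n)$ by $Q(n)$ and use the linear independence of the sequences $n^\mu\beta^n$.
\end{proof}

\begin{proof}[Proof of the Rigidity Theorem]
By Lemma \ref{dichotomy}, we have $h\prec x\eps_k$ for every $k$. If $f$ were not P-recursive, Proposition \ref{auxiliary} would therefore give integers $F(n)$ with $0<|F(n)|<1$. So $f$ has the form described in Corollary \ref{integral_recursive}. Since $h\prec x$, all $\alpha_j$ lie in $(0,4]$. By Kronecker's theorem, an algebraic integer with all conjugates in $[-2,2]$ has the form $2\cos(2\pi t)$ with $t\in\QQ$. Applying this to $\alpha_j-2$ finishes the proof.
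\end{proof}

\section{Construction: peak polynomials}\label{construction_section}

We fix $k\ge1$, and we set $\phi_i:=x/(\log_i)^7$ for $i=1,\dots,k$ and
$$m=(m_0,\dots,m_k):=\left(1/\phi_1,\ e^{1-\phi_1},\dots,e^{1-\phi_k}\right).$$
We have $x\phi_i'/\phi_i=1-7\eps_i$, and $\eps_i(z)\sim\eps_i(r)$ by Lemma \ref{sectors}(2). So by \eqref{rotation}, we can fix $a\in\frac12+\NN$ such that each $\phi_i$ is holomorphic, with bounded derivative, near the region $r\ge a$, $|\theta|\le\frac{3\pi}4$, and satisfies there
\begin{equation}\label{phi}
\frac12\le\frac{|\phi_i(z)|}{\phi_i(r)}\le2,\qquad(1-8\eps_i(r))|\theta|\le|\arg\phi_i(z)|\le|\theta|.
\end{equation}
We also take $a$ so large that, on $[a,\infty)$, we have $\log_k\ge2$, $\eps_i\le\frac1{40}$ and $\phi_i\ge2$, and each $\phi_i\eps_i$ is increasing. In particular, $m$ maps $[a,\infty)$ into $[0,\frac12]^{k+1}$.

For a polynomial or power series $P$, we let $|P|$ be the sum of the absolute values of its coefficients. The goal of this section is the following.

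\begin{prop}\label{peak}
For all sufficiently large $n$, there is $P_n\in\RR[X_0,\dots,X_k]$ such that $P_n(m(j))=0$ for $j\in J_{n-1}$, $P_n(m(n))=1$ and
$$|P_n|\le4^n\exp(O(n\eps_k(n))).$$
\end{prop}

Below, $n$ is large, implied constants depend only on $k$ and $a$, and functions on $[a,\infty)$ are identified with their restrictions to $J_n$. For $v:J_n\to\CC$, we set
$$\|v\|:=\inf\set{|P|:\ P\in\CC[X_0,\dots,X_k],\ P(m)=v\text{ on }J_n}.$$
Since $|m_0'|\ge x^{-2}$, the values of $m_0$ on $J_n$ are at least $n^{-2}$ apart. Lagrange interpolation in $X_0$ gives the second inequality in
\begin{equation}\label{lagrange}
\max_{J_n}|v|\le\|v\|\le(2n^2)^n\max_{J_n}|v|,
\end{equation}
and the first is clear. Thus $\|\cdot\|$ is a submultiplicative norm, and we have $\|1/\phi_1\|\le1$ and $\|e^{-\phi_i}\|\le1/e$. We set
$$Q:=\left\lceil\frac n{(\log n)^3}\right\rceil,\qquad M:=\left\lceil(\log n)^5\right\rceil,\qquad w:=\phi_1^{-Q}e^{-M\phi_1},$$
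so that
\begin{equation}\label{w}
\log\frac1{w(n)}=O\left(\frac n{(\log n)^2}\right).
\end{equation}
We estimate, by induction on $i$, the numbers
$$A_i:=\max_{0\le\lambda\le1}\left\|we^{-\lambda\phi_i}\right\|.$$

\subsection*{The initial step}
Here we use Hermite interpolation in the exponent $\lambda$.

\begin{lemma}\label{initial}
$A_1\le\exp\left(O\left(n/(\log n)^2\right)\right)$.
\end{lemma}

\begin{proof}
Consider the entire function $E(\zeta):=we^{-\zeta\phi_1}$, with values in $\CC^{J_n}$. For integers $p,q$ with $|p|\le M$ and $0\le q<Q$, we have
$$\left\|E^{(q)}(p)\right\|=\left\|\phi_1^{q-Q}e^{-(M+p)\phi_1}\right\|\le1.$$
So the Taylor polynomial $T_p$ of $E$ at $p$ of degree $Q-1$ satisfies $\|T_p(\zeta)\|\le e^{|\zeta-p|}$. Set $W(\zeta):=\prod_{p=-M}^M(\zeta-p)$, and let $\lambda\in\CC$ with $|\lambda|=\frac32$; note that $\lambda$ has distance at least $\frac12$ from $\ZZ$. By the residue theorem,
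\begin{align*}
E(\lambda)={}&\frac1{2\pi\ii}\int_{|\zeta|=4M}\left(\frac{W(\lambda)}{W(\zeta)}\right)^Q\frac{E(\zeta)}{\zeta-\lambda}\,d\zeta\\
&-\sum_{p=-M}^M\frac1{2\pi\ii}\int_{|\zeta-p|=\frac14}\left(\frac{W(\lambda)}{W(\zeta)}\right)^Q\frac{T_p(\zeta)}{\zeta-\lambda}\,d\zeta,
\end{align*}
since $(E-T_p)/W^Q$ is holomorphic at $p$.

On the large circle, $|W(\lambda)/W(\zeta)|\le\left(\frac{M+2}{3M}\right)^{2M+1}\le4^{-M}$, while \eqref{lagrange} gives $\|E(\zeta)\|\le(2n^2)^ne^{3M\phi_1(n)}=e^{O(n\log n)}$. As $MQ\ge n(\log n)^2$, the norm of the first integral tends to $0$.

For the small circles, note that $q-\frac14\ge\frac{q^2}{q+1}$ for $q\ge1$, so that $\prod_{q=1}^s(q-\frac14)\ge s!/(s+1)$. For $|\zeta-p|=\frac14$, this gives
$$|W(\zeta)|\ge\frac{(M+p)!\,(M-p)!}{4(M+p+1)(M-p+1)}\ge\frac{M!^2}{4(M+1)^2}.$$
Since $|W(\lambda)|\le(M+2)!^2$, we get $|W(\lambda)/W(\zeta)|\le4(M+2)^6$. Altogether, $\|E(\lambda)\|\le e^{O(Q\log M)}$ for $|\lambda|=\frac32$. By the maximum principle, the same bound holds for $\lambda\in[0,1]$.
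\end{proof}

\subsection*{Iteration}
Let $B_i$ be the Blaschke product with $s_j=\phi_i(j)$. The next lemma uses the Laplace transform and $B_i$ as in the classical proofs of the M\"untz--Sz\'asz theorem.

\begin{lemma}\label{resolvent}
For $\zeta\in\CC\setminus\phi_i(J_n)$, we have
$$\left\|\frac w{\phi_i-\zeta}\right\|\le
\begin{cases}
2A_i&\text{if }\re\zeta\le0,\\
2A_i/|B_i(\zeta)|&\text{if }\re\zeta\ge0.
\end{cases}$$
\end{lemma}

\begin{proof}
For $\lambda\ge0$, submultiplicativity gives $\|we^{-\lambda\phi_i}\|\le A_ie^{-\lfloor\lambda\rfloor}$. The first bound thus follows from
$$\frac w{\phi_i-\zeta}=\int_0^\infty e^{\lambda\zeta}\,we^{-\lambda\phi_i}\,d\lambda.$$
The function $\zeta\mapsto B_i(\zeta)w/(\phi_i-\zeta)$ extends holomorphically to the closed right half-plane, tends to $0$ at infinity, and has norm at most $2A_i$ on the imaginary axis. So the second bound follows from the maximum principle.
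\end{proof}

\begin{lemma}\label{step}
For $1\le i<k$, we have $A_{i+1}\le A_ie^{O(\eta)}$, where $\eta:=n\eps_i(n)/(\log_{i+1}n)^2$.
\end{lemma}

\begin{proof}
Set $Y:=n(\log_{i+1}n)^2$ and $s_j:=\phi_i(j)$, and let $\Gamma$ be the boundary of the region
$$\set{a\le r\le Y,\ |\theta|\le\tfrac\pi2+16\eps_i(r)}\ \cup\ \set{Y\le r\le n^3,\ |\theta|\le\tfrac\pi2}.$$
By \eqref{phi}, the function $\phi_i$ takes positive real values in this region only on the real axis, where its derivative is positive. So for $j\in J_n$, the only zero of $\phi_i-s_j$ in the region is a simple zero at $j$, and
$$w(j)e^{-\lambda\phi_{i+1}(j)}=\frac1{2\pi\ii}\int_\Gamma e^{-\lambda\phi_{i+1}(z)}\,\frac{w(j)}{\phi_i(z)-s_j}\,\phi_i'(z)\,dz.$$
The length of $\Gamma$ is $O(n^3)$. By Lemma \ref{resolvent}, it therefore suffices to show, for $z\in\Gamma$ and $\zeta:=\phi_i(z)$, that
\begin{enumerate}
\item[(a)] $-\re\phi_{i+1}(z)\le O(\eta)$;
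\item[(b)] $\log(1/|B_i(\zeta)|)\le O(\eta)$ if $\re\zeta>0$.
\end{enumerate}

(a) If $|\theta|\le\frac\pi2$, then $\re\phi_{i+1}(z)\ge0$ by \eqref{phi}. Otherwise $r\le Y$ and $|\arg\phi_{i+1}(z)|\le\frac\pi2+16\eps_i(r)$, so that
$$-\re\phi_{i+1}(z)\le32\phi_{i+1}(r)\eps_i(r)\le32\phi_{i+1}(Y)\eps_i(Y)\le\frac{32n\eps_i(n)}{(\log_{i+1}n)^5}.$$

(b) On the two curves $|\theta|=\frac\pi2+16\eps_i(r)$, we have
$$|\arg\zeta|\ge(1-8\eps_i(r))\left(\tfrac\pi2+16\eps_i(r)\right)\ge\tfrac\pi2,$$
so $\re\zeta\le0$ and there is nothing to prove.

On the arc $r=a$, the point $\zeta$ stays in a compact set that does not depend on $n$ and contains no $s_j$. So $s_j/|\zeta-s_j|$ is bounded, and \eqref{blaschke} gives the bound $O(\sum_j1/s_j)=O((\log n)^8)$.

On the rest of $\Gamma$ we have $r\ge Y$, hence $|\zeta|\ge\frac12\phi_i(Y)\ge\frac13s_n(\log_{i+1}n)^2\ge2s_n$. So $|\zeta-s_j|\ge|\zeta|/2$, and \eqref{blaschke} gives
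$$\log\frac1{|B_i(\zeta)|}\le\frac{8ns_n\re\zeta}{|\zeta|^2}.$$
On the arc $r=n^3$, this is $O(1)$, because $|\zeta|\ge n^2$. At the remaining points, $|\theta|\ge\frac\pi2$, so $\re\zeta\le4\pi\eps_i(n)|\zeta|$ by \eqref{phi}, and the bound is $O(\eta)$.
\end{proof}

\subsection*{The final step}
The germs $(\log x)^{-2}$ and $\eps_i/(\log_{i+1})^2$ are all $\prec\eps_k$. So Lemmas \ref{initial} and \ref{step} and the estimate \eqref{w} give
\begin{equation}\label{Ak}
A_k/w(n)\le\exp(O(n\eps_k(n))).
\end{equation}

\begin{proof}[Proof of Proposition \ref{peak}]
Set $s_j:=\phi_k(j)$, and let $\delta_n:J_n\to\{0,1\}$ be the characteristic function of $\{n\}$. As $\zeta\to s_n$, the vector $B_k(\zeta)w/(\zeta-\phi_k)$ tends to $B_k'(s_n)w(n)\delta_n$. By Lemma \ref{resolvent},
$$\|\delta_n\|\le\frac{2A_k}{w(n)|B_k'(s_n)|}=\frac{4s_nA_k}{w(n)}\prod_{j\in J_{n-1}}\frac{1+s_j/s_n}{1-s_j/s_n}.$$
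Each factor with $j<\sqrt n$ is at most $3$. On $[\sqrt n,n]$, we have $x\phi_k'/\phi_k\ge\beta:=1-7\eps_k(\sqrt n)$, so $s_j/s_n\le(j/n)^\beta$ for $j\ge\sqrt n$. The logarithm of the product of the corresponding factors is thus at most
\begin{align*}
n\int_0^1\log\frac{1+t^\beta}{1-t^\beta}\,dt&=n\sum_{p\text{ odd}}\frac2{p(p\beta+1)}\\
&\le\frac n\beta\sum_{p\text{ odd}}\frac2{p(p+1)}=\frac{n\log4}\beta,
\end{align*}
where we used that the integrand is increasing. Since $1/\beta=1+O(\eps_k(n))$, it follows from \eqref{Ak} that $\|\delta_n\|\le4^n\exp(O(n\eps_k(n)))$. Choose $P$ with $P(m)=\delta_n$ on $J_n$ and $|P|\le2\|\delta_n\|$, and let $P_n$ be obtained by taking the real parts of its coefficients.
\end{proof}

\section{Proof of the Interpolation Theorem}\label{interpolation_section}

We prove a more general statement, in which the condition at $n$ may depend on the earlier values.

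\begin{prop}\label{adaptive}
Let $h$ be supercritical, let $g,b\in\HH$, and let $\rho_n>0$ satisfy $\rho_n4^ne^{h(n)}\le b(n)$ for large $n$. Then, for all sufficiently large $n_0$ and all functions $\xi_n:\RR^{n-n_0}\to\RR$, $n\ge n_0$, there is a definable $f:[n_0,\infty)\to\RR$ such that $|f-g|\le b$ and
$$f(n)\in\xi_n(f(n_0),\dots,f(n-1))+\rho_n\ZZ\qquad\text{for all }n\ge n_0.$$
\end{prop}

\begin{proof}
By Lemma \ref{dichotomy}, there is $k$ with $x\eps_k\prec h$. Let $a$, $m$ and $P_n$ be as in Section \ref{construction_section} for this $k$. Take $n_0>a$ so large that $g$ and $b$ are defined and $b>0$ on $[n_0,\infty)$, and $\rho_n|P_n|/b(n)\le n^{-2}$ for $n\ge n_0$. Since $P_n(m(n))=1$, we can choose $t_n\in[0,\rho_n/b(n))$, by induction on $n\ge n_0$, such that
$$y_n:=g(n)+b(n)\sum_{p=n_0}^nt_pP_p(m(n))\ \in\ \xi_n(y_{n_0},\dots,y_{n-1})+\rho_n\ZZ.$$
Then $\sum_nt_n|P_n|\le1$, so $G:=\sum_nt_nP_n$ is a real power series with $|G|\le1$. Its sum is analytic on the open unit polydisc, so its restriction to $[0,\frac12]^{k+1}$ is definable. Hence
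$$f:=g+b\cdot G(m_0,\dots,m_k)$$
is definable on $[n_0,\infty)$ and satisfies $|f-g|\le b$. Finally, $f(n)=y_n$, because $P_p(m(n))=0$ for $p>n$.
\end{proof}

The Interpolation Theorem is the case where $b=4^xe^h$, $\rho_n=1$ and each $\xi_n$ is constant.

\begin{proof}[Proof of Corollary \ref{classes}]
In case (1), let $f:=x^d\sum_\beta\beta^x$, where $\beta$ ranges over the conjugates of $4\cos^2(\pi/q)$. These are positive algebraic integers, and $4\cos^2(\pi/q)$ is the largest of them. In case (2), apply the Interpolation Theorem with $h/2$ in place of $h$ and $\xi_n=0$.

Conversely, if (2) fails, then $\max\{1,\log(g/4^x)\}$ is subcritical. So the Rigidity Theorem applies to any integer-valued $f\asymp g$. The largest $\alpha_j$ is the largest of its conjugates, so it has the form $4\cos^2(\pi/q)$, and (1) holds.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (1) is contained in the Rigidity Theorem. For part (2), choose $k$ with $x\eps_k\prec h$. By Corollary \ref{classes}, for each $c>0$ there is an integer-valued $f_c\in\HH$ with $f_c\sim c\,4^x\exp(x\eps_k)$. These germs are distinct and bounded by $4^xe^h$. None of them is an exponential polynomial, since a nonzero exponential polynomial is $\asymp x^d\alpha^x$ for some $d$ and $\alpha$.
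\end{proof}

\section{Proof of the Concordance Theorem}

We fix $l\ge1$ and set
$$\Lambda(N):=\prod_{i=1}^l\lcm\left(1,\dots,\lfloor N/i\rfloor\right),$$
where the least common multiple of the empty set is $1$. The exponent of a prime $p$ in $\Lambda(N)$ is
\begin{equation}\label{valuation}
\sum_{s\ge1}\min\set{l,\lfloor N/p^s\rfloor},
\end{equation}
and $\log\Lambda(N)\sim\gamma_lN$ by the prime number theorem. Divisibility properties like those in the next lemma are known, see Bhargava \cite{Bh} and \cite[Section 4]{BMRW}; we include the short proof.

\begin{lemma}\label{divisibility}
\begin{enumerate}
\item Let $N\ge l$ and $F:\{n-N,\dots,n\}\to\ZZ$. Assume that $F$ vanishes away from $n$ and agrees on any $l+1$ points with some polynomial in $\ZZ[X]$. Then $\Lambda(N)$ divides $F(n)$.
\item On any $l+1$ integers, $\Lambda(N)\binom XN$ agrees with some polynomial in $\ZZ[X]$.
\end{enumerate}
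\end{lemma}

\begin{proof}
(1) For distinct $d_1,\dots,d_l\in\{1,\dots,N\}$, a polynomial in $\ZZ[X]$ vanishing at each $n-d_i$ has value at $n$ divisible by $d_1\cdots d_l$. Given a prime $p$, choose the $d_i$ with the largest possible exponents of $p$. The exponent of $p$ in their product is then \eqref{valuation}.

(2) By Newton's interpolation formula, it suffices to show that the divided differences of order $t\le\min\{l,N\}$ at distinct integers are integers. By the Leibniz rule, such a divided difference of $X(X-1)\cdots(X-N+1)$ is a sum of terms, each a product of $t+1$ blocks of consecutive integers whose lengths satisfy $b_0+\dots+b_t=N-t$. Such a term is divisible by $b_0!\cdots b_t!$. For every prime power $q$, we have $N+1=\sum_i(b_i+1)\le q\sum_i(\lfloor b_i/q\rfloor+1)$, so that
$$\lfloor N/q\rfloor-\sum_i\lfloor b_i/q\rfloor\le\min\set{l,\lfloor N/q\rfloor}.$$
By \eqref{valuation}, it follows that $N!$ divides $\Lambda(N)\,b_0!\cdots b_t!$.
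\end{proof}

\begin{proof}[Proof of the Concordance Theorem]
(1) Suppose that $f$ is not P-recursive, and apply Proposition \ref{auxiliary}, with $a$ at least as large as in the definition of concordance. The functions $F$ obtained there are $l$-concordant with the same $a$. So Lemma \ref{divisibility}(1) gives
$$e^{(\gamma_l+o(1))n}\le|F(n)|\le O\left((C/4)^n\right)$$
for infinitely many $n$, a contradiction.

Hence $f=\sum_jP_j(x)\alpha_j^x$ as in Corollary \ref{integral_recursive}. Let $K$ be a number field containing the $\alpha_j$ and the coefficients of the $P_j$, and fix a large integer $n$. If $p$ is a large prime that splits completely in $K$ and $\mathfrak p$ is a prime of $K$ above $p$, then $\alpha_j^p\equiv\alpha_j$ modulo $\mathfrak p$. By concordance,
$$0\equiv f(n+p)-f(n)\equiv\sum_j(\alpha_j-1)P_j(n)\alpha_j^n\pmod{\mathfrak p}.$$
There are infinitely many such $p$, so the last sum is zero. As this holds for all large $n$, every $\alpha_j$ equals $1$.

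(2) Choose $C_1$ with $4e^{\gamma_l}<C_1<C$, and apply Proposition \ref{adaptive} with $g=C^x$, $b=C_1^x$, $h=x/\log x$ and $\rho_n=\Lambda(n)$. The $N$-th forward difference $\Delta^Nf(n_0)$ is the sum of $f(n_0+N)$ and a function of the earlier values, and $\Lambda(N)$ divides $\Lambda(n_0+N)$. So we can choose the $\xi_n$ such that $\Delta^Nf(n_0)\in\Lambda(N)\ZZ$ for all $N$. Then $f\sim C^x$ and
$$f(n)=\sum_{N\ge0}\Delta^Nf(n_0)\binom{n-n_0}N\qquad\text{for }n\ge n_0,$$
where only finitely many terms are nonzero for each $n$. By Lemma \ref{divisibility}(2), the germ $f$ is $l$-concordant.
\end{proof}

\section{Concluding remarks}

Each of our counterexamples involves a restricted analytic function $G$ that is built for the purpose. We do not know whether there is a counterexample definable in $\RR_{\exp}$. By the Rigidity Theorem and Corollary \ref{integral_recursive}, it would have to grow at least like $4^x\exp(x\eps_k)$ for some $k$, and it could not be P-recursive.

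The Rigidity Theorem does not extend to all o-minimal expansions of $\Ranexp$. Van den Dries and Speissegger \cite{DS} construct one that defines the Gamma function on $(0,\infty)$, and hence the integer-valued germ $\Gamma(2x+1)/\Gamma(x+1)^2\sim4^x/\sqrt{\pi x}$. This germ is P-recursive, so Proposition \ref{precursive} fails in that structure. It would be interesting to know whether an integer-valued germ definable there and bounded by $4^x$ must still be P-recursive.

Finally, the Concordance Theorem leaves open the single value $C=4e^{\gamma_l}$.

\end{document}
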